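\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Mc}{\mathfrak{M}_{1,c}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\G}{\Gamma}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newcommand{\vol}{\mathrm{vol}}

\begin{document}
\title{Cooperation principle, spectral gap and stability\\ for random dynamics on compact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

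\begin{abstract}
Sumi proved that, for an open and dense set of i.i.d.\ random polynomial systems, the averaged dynamics converges exponentially fast at every point and is stable under perturbation. We prove the same for random diffeomorphisms of an arbitrary closed manifold. The good systems form a set which is $C^1$-open and $C^r$-dense for every $1\le r\le\infty$, and finitely generated systems are dense in it. For each of them the transition operator has a spectral gap on a Besov space of H\"older continuous functions. Hence there are finitely many ergodic stationary measures, they describe the orbit of every initial point, and they vary continuously with the system. Lyapunov exponents may be positive or zero. The mechanism is contraction of volume rather than of distance, and it also applies to non-invertible local diffeomorphisms. We also describe the bifurcations caused by increasing the noise, and prove real-analytic dependence on the probability parameters.
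\end{abstract}

\section{Introduction}

Noise can make a dynamical system simpler. Matsumoto and Tsuda \cite{MT} saw this in numerical experiments with interval maps, and Forn\ae ss and Sibony \cite{FS} proved a version of it for small random perturbations of a rational map. Sumi \cite{S1,S2} then discovered that for complex polynomials it is the rule, even when the noise takes only finitely many values. He named the phenomenon the \emph{cooperation principle}, and presented its generic validity as the random counterpart of the density of hyperbolicity. The purpose of this paper is to show that the principle depends neither on complex analysis, nor on low dimension, nor on the contraction of distances.

Let $Y$ be a metric space of continuous self-maps of a compact space $X$. We write $\Mc(Y)$ for the set of Borel probability measures $\tau$ on $Y$ whose support $\G_\tau$ is compact. As in \cite{S2}, it carries the topology $\OO$ in which $\tau_i\to\tau$ means weak convergence of the measures together with Hausdorff convergence of their supports. The random orbit of $x\in X$ is $x_n=f_n\circ\cdots\circ f_1(x)$, where the $f_j$ are independent with law $\tau$. The \emph{transition operator} on $C(X)$ is
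\[
M_\tau\varphi(x)=\int\varphi(f(x))\,d\tau(f).
\]
A probability measure on $X$ is \emph{stationary} if it is fixed by the dual $M_\tau^*$. An eigenvalue of modulus one is called \emph{unitary}, and $U_\tau\subset C(X)$ denotes the span of the corresponding eigenvectors. A set $L$ is \emph{invariant} if $f(L)\subset L$ for all $f\in\G_\tau$. The minimal non-empty compact invariant sets form the set $\Min(\tau)$. Finally, $T_{L,\tau}(x)$ is the probability that $\dist(x_n,L)\to0$.

\begin{thm}[Sumi \cite{S2}]\label{t:sumi}
Let $\mathcal P$ be the space of complex polynomials of degree at least two, acting on the Riemann sphere. For $\tau$ in an open and dense subset of $\Mc(\mathcal P)$, the numbers $\sharp\Min(\tau)$ and $\dim U_\tau$ are finite and locally constant. For H\"older continuous $\varphi$, the functions $M_\tau^n\varphi$ approach $U_\tau$ exponentially fast. The functions $T_{L,\tau}$ are H\"older continuous and depend continuously on $\tau$.
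\end{thm}

The proof rests on Montel's theorem and the Schwarz lemma. They show that generically almost every orbit enters a region where all long compositions are contractions, a property called mean stability. Sumi \cite{S3} extended this approach to polynomial automorphisms of $\mathbb C^2$. For smooth maps it is not available: there are open sets of systems in which every composition expands some direction at every point (Example~\ref{e:anosov}). Our main result is that the conclusions survive.

\begin{thm}[Cooperation principle for diffeomorphisms, see Theorems~\ref{t:gap}, \ref{t:stab} and \ref{t:dense}]\label{t:main}
Let $X$ be a closed connected manifold. There is an open set $\mathcal S\subset\Mc(\Diff^1(X))$ which, for every $1\le r\le\infty$, contains a dense subset of $\Mc(\Diff^r(X))$ consisting of finitely supported measures, and on which the following hold.
\begin{itemize}
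\item[\rm(1)] There are finitely many minimal sets, and each carries exactly one stationary measure. For \emph{every} $x\in X$, almost every orbit of $x$ equidistributes towards one of these measures. The functions $T_{L,\tau}$ are H\"older continuous.
\item[\rm(2)] $M_\tau$ is quasi-compact on a Banach space $B$ with $C^1(X)\subset B\subset C^\gamma(X)$ for some $\gamma>0$. There is $q\ge1$ such that, for every H\"older continuous $\varphi$, the sequence $M_\tau^{qn}\varphi$ converges exponentially fast, uniformly on $X$.
\item[\rm(3)] The numbers $\sharp\Min(\tau)$ and $\dim U_\tau$ are locally constant, and the rate in {\rm(2)} is locally uniform. The ergodic stationary measures and the functions $T_{L,\tau}$ depend continuously on $\tau$.
\end{itemize}
\end{thm}

Palis \cite{Pa} conjectured that a dense set of diffeomorphisms have finitely many stochastically stable physical measures, whose basins cover almost every point. Theorem~\ref{t:main} is the i.i.d.\ analogue, with ``dense'' improved to ``open and dense'' and ``almost every point'' to ``every point''. For a single diffeomorphism the first improvement is ruled out by the work of Newhouse \cite{Ne}.

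Earlier results fall into three groups.

If the transition probabilities are absolutely continuous, finiteness is known from the work of Ara\'ujo \cite{Ar} and of Barrientos, Nakamura, Nakano and Toyokawa \cite{BNNT}. Zmarrou and Homburg \cite{ZH} proved generic stability within such a class. These systems have empty interior for $\OO$, and none of them is finitely generated.

If all Lyapunov exponents are negative, there is a spectral gap on H\"older spaces; see Barrientos and Malicet \cite{BM}. On the circle, local contraction holds whenever the maps have no common invariant measure \cite{Ma}.

For singular noise with a positive exponent the problem belongs to measure rigidity. Brown and Rodriguez Hertz \cite{BR} classified hyperbolic stationary measures on surfaces, and Brown, Eskin, Filip and Rodriguez Hertz \cite{BEFR} obtained rigidity theorems in all dimensions. These results are qualitative. DeWitt and Dolgopyat \cite{DD} proved an essential spectral gap for conservative coexpanding systems on Sobolev spaces of small index (see also \cite{DDZ}), but such spaces do not detect individual points. B\'enard and Zhang \cite{BZ} proved equidistribution from every point with infinite orbit, without a rate, for $C^2$ systems close to conservative ones satisfying gap and pinching conditions. To our knowledge, even the finiteness in (1) was not known on an open and dense set in arbitrary dimension.

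Our proof uses an explicit finite-time condition, which we call \emph{mean dispersion} (Definition~\ref{d:md}). Let $d=\dim X$. On high-frequency distributions in the critical Sobolev space $H^{-d/2}$, a linear map $A$ multiplies the energy in the direction $\xi$ by $|\det A|^{-1}|A^{-T}\xi|^{-d}$. The average of this factor over the unit sphere is exactly one, however much $A$ distorts. So if the noise spreads directions, the Lyapunov exponents cost nothing at the critical index. On the other hand, contraction of volume sends the energy to small sets that depend on the random map, and averaging then produces an exponential gain. Interpolation with the trivial $L^\infty$ bound carries this gain to the critical index $d/p<1$ in $L^p$, where $C^1$ maps act. The gain allows us to go slightly above the critical index, into a space of continuous functions.

Several ingredients come from earlier work. Sobolev estimates for random maps by means of an averaged symbol appear in \cite{DD,BFP}, and dyadic decompositions of transfer operators in \cite{BT}. That the absence of a common invariant measure forces volume contraction goes back to Baxendale \cite{Ba}. The $L^2$ convexity argument we use for it is close to that of Gorodetski, Kleptsyn and Monakov \cite{GKM}. Obtaining stability by enlarging the noise is an idea from \cite{S2,ZH}.

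\begin{rem}
We do not allow critical points, so our results do not contain Theorem~\ref{t:sumi}. Volume-preserving systems are never mean dispersive, although they are limits of such systems. As in \cite{S2}, the number of generators used to approximate a given system depends on the accuracy.
\end{rem}

Section~\ref{Pre} contains the definitions and Section~\ref{Results} the full statements. Section~\ref{Tools} collects the known results that we use. The proofs occupy Section~\ref{Proofs}, and Section~\ref{Examples} gives examples.

\section{Preliminaries}\label{Pre}

From now on $X$ is a closed connected $C^\infty$ Riemannian manifold of dimension $d\ge1$, with normalized volume $\vol$. Let $\End^r(X)$ be the space of $C^r$ local diffeomorphisms of $X$ with the $C^r$ topology. It contains $\Diff^r(X)$ as an open subset. A \emph{system} is an element of $\Mc(\End^1(X))$. Neighborhoods of systems refer to the metrizable topology $\OO$ on this space.

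Let $\tau^n$ be the law of $f_n\circ\cdots\circ f_1$. Then $M_\tau^n=M_{\tau^n}$, and $\tau\mapsto\tau^n$ is continuous. If $\tau_i\to\tau$, then $\G_\tau\cup\bigcup_i\G_{\tau_i}$ is compact.

\begin{df}
For $f\in\End^1(X)$ put $J_f(x)=|\det Df_x|$. Let $S^*X$ be the unit cotangent bundle. For $\xi\in S_x^*X$ put
\[
f_*\xi=\xi\circ(Df_x)^{-1},\qquad \hat f(\xi)=\frac{f_*\xi}{|f_*\xi|},\qquad w_f(\xi)=J_f(x)^{-1}|f_*\xi|^{-d}.
\]
\end{df}

The chain rule gives $w_{g\circ f}=w_f\cdot(w_g\circ\hat f)$. The volume of the ellipsoid $\{\xi\in T_x^*X:|f_*\xi|\le1\}$ is $J_f(x)$ times that of the unit ball. In polar coordinates this says that
\begin{equation}\label{eq:one}
\int_{S_x^*X}w_f(\xi)\,d\xi=1,
\end{equation}
where $d\xi$ is the rotation-invariant probability measure. Let $\widehat{\vol}$ be the probability measure $d\xi\,d\vol(x)$ on $S^*X$.

\begin{df}\label{d:md}
For a system $\tau$ put
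\begin{gather*}
a(\tau)=\max_{x\in X}\int\log J_f(x)\,d\tau(f),\qquad
b(\tau)=\max_{y\in X}\int\sum_{f(x)=y}\frac{1}{J_f(x)}\,d\tau(f),\\
c(\tau)=\max_{\xi\in S^*X}\int w_f(\xi)\,d\tau(f).
\end{gather*}
We call $\tau$ \textbf{mean dispersive} if, for some $N\ge1$,
\[
a(\tau^N)+\log b(\tau^N)+\log c(\tau^N)<0.
\]
\end{df}

\begin{rem}\label{r:abc}
The number $b(\tau)$ is the maximum of the density of $M_\tau^*\vol$. Thus $b\ge1$, and $c\ge1$ by (\ref{eq:one}). The chain rule and independence give $b(\tau^n)\le b(\tau)^n$ and $c(\tau^n)\le c(\tau)^n$. The three integrands are jointly continuous in the map and the point, so $a,b,c$ are continuous. In particular, mean dispersion is an open condition.
\end{rem}

\begin{df}\label{d:noise}
Fix $C^\infty$ vector fields $V_1,\dots,V_m$ on $X$ whose lifts to $S^*X$ span every tangent space of $S^*X$, and such that $V_1(x)=-x$ near the origin of some chart. Such fields exist by compactness, since the lifts of the affine vector fields of a chart span the tangent spaces over that chart. For $t\in\RR^m$ let $g_t$ be the time-one map of $\sum t_jV_j$. Fix $\eps_0>0$ such that $t\mapsto\hat g_t(\xi)$ is a submersion on $\{|t|<2\eps_0\}$ for every $\xi\in S^*X$.

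For a system $\tau$ and $0<\eps<\eps_0$, let $\tau_\eps$ be the law of $g_t\circ f$, where $f$ has law $\tau$ and $t$ is independent of $f$ and uniform on $\{|t|\le\eps\}$.
\end{df}

The system $\tau_\eps$ depends continuously on $\eps$. If $\tau\in\Mc(\End^r(X))$, then $\tau_\eps\to\tau$ in this space as $\eps\to0$. The implicit function theorem and compactness give two properties.
\begin{itemize}
\item[(N1)] There is $C_\eps$ such that, for all $\xi\in S^*X$, the law of $\hat g_t(\xi)$ is at most $C_\eps\widehat{\vol}$. Hence the law of $g_t(x)$ is at most $C_\eps\vol$ for all $x\in X$.
\item[(N2)] For $0\le\eps<\eps'<\eps_0$ there is $\delta>0$ such that, if $|t|\le\eps$ and $\dist(y,g_t(x))<\delta$, then $y=g_{t'}(x)$ for some $|t'|\le\eps'$.
\end{itemize}

\begin{df}\label{d:besov}
Fix finitely many charts $\Phi_\alpha:X_\alpha\to\RR^d$ and functions $\chi_\alpha\in C_c^\infty(X_\alpha)$ with $\chi_\alpha\ge0$ and $\sum\chi_\alpha^2=1$. Fix compact neighborhoods $Y_\alpha\subset X_\alpha$ of $\supp\chi_\alpha$. For $\varphi\in C(X)$ put $\varphi_\alpha=(\chi_\alpha\varphi)\circ\Phi_\alpha^{-1}$, extended by zero to $\RR^d$.

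Fix a smooth radial $\psi:\RR^d\to[0,1]$ equal to $1$ on $\{|\xi|\le1\}$ and to $0$ on $\{|\xi|\ge2\}$. Let $P_j$ be the Fourier multiplier with symbol $\psi(2^{-j}\xi)$. Put $\Delta_0=P_0$ and $\Delta_j=P_j-P_{j-1}$ for $j\ge1$, so that $P_{j+1}\Delta_j=\Delta_j$. For $p<\infty$ and $d/p<\sigma<1$, let $B^{\sigma,p}$ be the space of $\varphi\in C(X)$ with
\[
\|\varphi\|_{\sigma,p}:=\max_\alpha\sup_{j\ge0}2^{j\sigma}\|\Delta_j\varphi_\alpha\|_{L^p(\RR^d)}<\infty .
\]
\end{df}

\section{Results}\label{Results}

\subsection{Spectral properties of $M_\tau$}\label{Spectral}

\begin{thm}[Disappearance of chaos at an exponential rate]\label{t:gap}
Let $\tau$ be mean dispersive. Then there are $p>d$, $\sigma\in(d/p,1)$, $\lambda\in(0,1)$ and $C>0$ with the following properties.
\begin{itemize}
\item[\rm(1)] $U_\tau$ is a finite-dimensional subspace of $B^{\sigma,p}$. There is a projection $\pi_\tau:C(X)\to U_\tau$ of norm one such that
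\[
\|M_\tau^n(\varphi-\pi_\tau\varphi)\|_{\sigma,p}\le C\lambda^n\|\varphi\|_{\sigma,p}\qquad(\varphi\in B^{\sigma,p},\ n\ge0).
\]
\item[\rm(2)] $\|M_\tau^n(\varphi-\pi_\tau\varphi)\|_\infty\to0$ for every $\varphi\in C(X)$. For $\varphi\in C^\gamma(X)$, $0<\gamma<1$, this quantity is at most $C_\gamma\lambda^{\gamma n/2}\|\varphi\|_{C^\gamma}$.
\item[\rm(3)] Every unitary eigenvalue is a root of unity of order at most $\dim U_\tau$.
\item[\rm(4)] $\Min(\tau)$ is finite. Each $L\in\Min(\tau)$ carries a unique stationary measure $\mu_{L,\tau}$, whose support is $L$. Every stationary measure is a convex combination of these.
\item[\rm(5)] For every $x\in X$, almost surely there is $L\in\Min(\tau)$ with $\dist(x_n,L)\to0$ and $\frac1n\sum_{j<n}\delta_{x_j}\to\mu_{L,\tau}$. The functions $T_{L,\tau}$ form a basis of $\ker(M_\tau-I)\subset B^{\sigma,p}$.
\end{itemize}
\end{thm}

\begin{thm}[Dependence on the probabilities]\label{t:analytic}
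Let $f_1,\dots,f_s\in\End^1(X)$. For a probability vector $v$ with positive entries put $\tau(v)=\sum v_j\delta_{f_j}$. Suppose that $\tau(v_0)$ is mean dispersive, and let $L\in\Min(\tau(v_0))$. Then, for suitable $\sigma$ and $p$, the maps
\[
v\mapsto T_{L,\tau(v)}\in B^{\sigma,p},\qquad v\mapsto\mu_{L,\tau(v)}\in(B^{\sigma,p})^*
\]
are real-analytic near $v_0$.
\end{thm}

The partial derivatives of $T_{L,\tau(v)}$ in $v$ are therefore H\"older continuous on $X$. They correspond to the complex Takagi functions of \cite{S2}.

\subsection{Stability and bifurcation}\label{Stability}

\begin{thm}[Noise produces mean dispersion]\label{t:noise}
Let $\tau$ be a system and $0<\eps<\eps_0$.
\begin{itemize}
\item[\rm(1)] $\tau_\eps$ is mean dispersive if and only if $\iint\log J_f\,d\mu\,d\tau_\eps(f)<0$ for every $\tau_\eps$-stationary measure $\mu$.
\item[\rm(2)] If $\G_\tau\subset\Diff^1(X)$, then $\tau_\eps$ is mean dispersive.
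\end{itemize}
\end{thm}

By openness, Theorem~\ref{t:gap} then applies to all systems near $\tau_\eps$, however singular they are.

\begin{df}
A mean dispersive system $\tau$ is \textbf{stable} if $\nu\mapsto\dim U_\nu$ is constant near $\tau$. The stable systems form an open set.
\end{df}

\begin{thm}[$\OO$-stability]\label{t:stab}
Let $\tau$ be mean dispersive. Then $\dim U_\nu\le\dim U_\tau$ for all $\nu$ near $\tau$. If $\tau$ is stable, then the following also hold.
\begin{itemize}
\item[\rm(1)] Near $\tau$, the unitary eigenvalues, their multiplicities and $\sharp\Min(\nu)$ are constant, and Theorem~\ref{t:gap} holds with constants independent of $\nu$.
\item[\rm(2)] Let $\nu_i\to\tau$. Then $\pi_{\nu_i}\varphi\to\pi_\tau\varphi$ uniformly for each $\varphi\in C(X)$. For large $i$ there are bijections $L\mapsto L_i$ from $\Min(\tau)$ to $\Min(\nu_i)$ such that $\mu_{L_i,\nu_i}\to\mu_{L,\tau}$ weakly and $T_{L_i,\nu_i}\to T_{L,\tau}$ uniformly.
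\end{itemize}
\end{thm}

\begin{thm}[Bifurcation and density of stable systems]\label{t:dense}
Let $1\le r\le\infty$.
\begin{itemize}
\item[\rm(1)] Let $\tau\in\Mc(\Diff^r(X))$. The function $D(\eps)=\dim U_{\tau_\eps}$ is finite and non-increasing on $(0,\eps_0)$. For each $\eps_1\in(0,\eps_0)$, the system $\tau_\eps$ is stable for all but at most $D(\eps_1)-1$ values of $\eps\in[\eps_1,\eps_0)$.
\item[\rm(2)] The finitely supported stable systems are dense in $\Mc(\Diff^r(X))$.
\end{itemize}
\end{thm}

Theorem~\ref{t:main} follows from Theorems~\ref{t:gap}, \ref{t:stab} and \ref{t:dense}. Take for $\mathcal S$ the set of stable systems of diffeomorphisms, and put $q=(\dim U_\tau)!$.

\section{Tools}\label{Tools}

We use the following standard facts of Littlewood--Paley theory \cite[Chapter 2]{BCD}. The operators $P_j$ and $\Delta_j$ are bounded on $L^p(\RR^d)$, uniformly in $j$ and in $1\le p\le\infty$. Moreover,
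\begin{equation}\label{eq:bern}
\|\nabla\Delta_ju\|_p\le C2^j\|\Delta_ju\|_p,\qquad
\|\Delta_ju\|_p\le C2^{-j}(\|u\|_p+\|\nabla u\|_p),
\end{equation}
and $\|\Delta_ju\|_\infty\le C2^{jd/p}\|\Delta_ju\|_p$. Consequently $B^{\sigma,p}$ is a Banach space, with continuous inclusions
\[
C^1(X)\subset B^{\sigma,p}\subset C^{\sigma-d/p}(X).
\]
In particular, it is dense and compactly embedded in $C(X)$. For $\varphi\in B^{\sigma,p}$, the series $\sum_j\Delta_j\varphi_\alpha$ converges to $\varphi_\alpha$ uniformly and in $L^p$.

An integral operator whose kernel is dominated by $k(x-x')$ has norm at most $\|k\|_1$ on $L^2$. Applying this to the kernels of commutators, we see that for a bounded uniformly continuous function $h$,
\begin{equation}\label{eq:comm}
\|hP_j-P_jh\|_{L^2\to L^2}+\|h\Delta_j-\Delta_jh\|_{L^2\to L^2}\to0\qquad(j\to\infty).
\end{equation}
The convergence is uniform over bounded, uniformly equicontinuous families of functions $h$.

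\begin{thm}[Hennion \cite{He}; Keller and Liverani \cite{KL}]\label{t:KL}
Let $(B,\|\cdot\|)$ be a Banach space compactly embedded in $C(X)$. Let $M,M_1,M_2,\dots$ be operators on $B$ which do not increase $\|\cdot\|_\infty$. Suppose that each of them satisfies
\[
\|M^n\varphi\|\le C\theta^n\|\varphi\|+C\|\varphi\|_\infty\qquad(n\ge0)
\]
with the same constants $C$ and $\theta<1$.
\begin{itemize}
\item[\rm(1)] The spectrum of $M$ in $\{|z|>\theta\}$ consists of isolated eigenvalues of finite algebraic multiplicity.
\item[\rm(2)] Suppose that $\sup_{\|\varphi\|\le1}\|M_i\varphi-M\varphi\|_\infty\to0$. Let $\lambda\in(\theta,1)$ be such that $M$ has no spectrum on $\{|z|=\lambda\}$. Around each eigenvalue $z$ of $M$ with $|z|>\lambda$ take a sufficiently small disk $D_z$. Then, for large $i$, the spectrum of $M_i$ lies in $\{|z|<\lambda\}\cup\bigcup_zD_z$. The Riesz projections $Q_{i,z}$ of $M_i$ and $Q_z$ of $M$ for $D_z$ have the same rank, and
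\[
\sup_{\|\varphi\|\le1}\|Q_{i,z}\varphi-Q_z\varphi\|_\infty\to0,\qquad
\Big\|M_i^n\Big(I-\sum_zQ_{i,z}\Big)\Big\|\le C'\lambda^n,
\]
with $C'$ independent of $i$ and $n$.
\end{itemize}
\end{thm}

\section{Proofs}\label{Proofs}

\subsection{Proofs of results in \ref{Spectral}}

Given two charts $\alpha,\beta$ and $f\in\End^1(X)$, put
\[
F=\Phi_\alpha\circ f\circ\Phi_\beta^{-1},\qquad e_f=(\chi_\beta\cdot\chi_\alpha\circ f)\circ\Phi_\beta^{-1}.
\]
The function $e_f$ is $C^1$, takes values in $[0,1]$, and has compact support in the domain of $F$. We abbreviate $J_f(\Phi_\beta^{-1}x)$ to $J_f(x)$. For a continuous cutoff $\vartheta:(0,\infty)\to[0,1]$, define
\begin{gather*}
T_\tau^\vartheta u(x)=\int e_f(x)\,\vartheta(J_f(x))\,u(F(x))\,d\tau(f),\\
b_\vartheta(\tau)=\max_{y\in X}\int\sum_{f(x)=y}\vartheta(J_f(x))^2\,d\tau(f).
\end{gather*}
We write $T_\tau$ when $\vartheta\equiv1$, and $T_\tau^{\beta\alpha}$ if the charts need to be displayed. Since $\sum\chi_\alpha^2=1$,
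\begin{equation}\label{eq:local}
(M_\tau\varphi)_\beta=\sum_\alpha T_\tau^{\beta\alpha}\varphi_\alpha .
\end{equation}

The next lemma is the estimate at the critical index. Its point is that the constant $C_0$ does not depend on the maps.

\begin{lem}\label{l:key}
There is $C_0$, depending only on $X$ and the choices in Definition~\ref{d:besov}, with the following property. Given a compact set $\KK\subset\End^1(X)$, a cutoff $\vartheta$, an integer $i$ and $\eta>0$, there is $k_0$ such that
\[
\|\Delta_kT_\tau^\vartheta P_{k+i}\|_{L^2\to L^2}^2\le C_0\,2^{id}\,b_\vartheta(\tau)\,c(\tau)+\eta
\]
for all $k\ge k_0$ and all $\tau$ supported in $\KK$.
\end{lem}

\begin{proof}
Write $\Delta=\Delta_k$ and $P=P_{k+i}$, and let $u,v$ be unit vectors in $L^2(\RR^d)$. We use a small parameter $\delta>0$. Constants $C_\KK$ may depend on $\KK$ but not on $\delta$ or $k$. The symbol $o(1)$ refers to $k\to\infty$ with $\KK,\vartheta,i,\delta$ fixed, and is uniform in $f,\tau,u,v$.

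\emph{Step 1: localization.} Choose finitely many real smooth functions $\rho_l$, compactly supported in balls $B_l=B(x_l,\delta)\subset\RR^d$, such that $\sum\rho_l^2\le1$, with equality on $\Phi_\beta(\supp\chi_\beta)$. For a given $f$, sums over $l$ will run over those $l$ for which $B_l$ meets $\supp e_f$.

By compactness of $\KK$, the following hold for all such pairs $(f,l)$ once $\delta$ is small. We have $B_l\subset\Phi_\beta(Y_\beta)$ and $f(\Phi_\beta^{-1}B_l)\subset Y_\alpha$. The matrix $A=DF(x_l)$ satisfies $\|A^{\pm1}\|\le C_\KK$, and
\begin{equation}\label{eq:lin}
|F(x)-F(x')-A(x-x')|\le\omega(\delta)|x-x'|\qquad(x,x'\in B_l),
\end{equation}
where $\omega(\delta)\to0$ as $\delta\to0$. In particular, $F$ is uniformly bi-Lipschitz on $B_l$.

Put $Z_{f,l}u=1_{B_l}\cdot(u\circ F)$. These operators are uniformly bounded on $L^2$. Put
\[
h_{f,l}=\big(\rho_l\,e_f\,\vartheta(J_f)\big)\circ(F|_{B_l})^{-1}
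\]
on $F(B_l)$, and $h_{f,l}=0$ elsewhere. For fixed $\delta$, these functions form a bounded, uniformly equicontinuous family on $\RR^d$. By construction,
\begin{equation}\label{eq:h}
T_\tau^\vartheta u=\int\sum_l\rho_l\,Z_{f,l}(h_{f,l}u)\,d\tau(f),\qquad
\int\sum_lh_{f,l}(y)^2\,d\tau(f)\le b_\vartheta(\tau).
\end{equation}

\emph{Step 2: separation in space.} Let $v_l=\rho_l\Delta v$, so that $\sum\|v_l\|_2^2\le1$. Commuting $h_{f,l}$ with $P$ by (\ref{eq:comm}), we get
\[
\langle\Delta T_\tau^\vartheta Pu,v\rangle=\int\sum_l\langle h_{f,l}u,\;PZ_{f,l}^*v_l\rangle\,d\tau(f)+o(1).
\]
The Cauchy--Schwarz inequality and (\ref{eq:h}) give
\begin{equation}\label{eq:cs}
|\langle\Delta T_\tau^\vartheta Pu,v\rangle|\le b_\vartheta(\tau)^{1/2}\Big(\int\sum_l\|PZ_{f,l}^*v_l\|_2^2\,d\tau(f)\Big)^{1/2}+o(1).
\end{equation}

\emph{Step 3: linearization.} The operator $P^2$ is convolution with $G(z)=2^{(k+i)d}G_0(2^{k+i}z)$, where $G_0$ is a fixed Schwartz function. Hence
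\[
\|PZ_{f,l}^*v_l\|_2^2=\iint G\big(F(x)-F(x')\big)\,v_l(x)\overline{v_l(x')}\,dx\,dx'.
\]
Let $x,x'\in B_l$ and $z=2^{k+i}(x-x')$. By (\ref{eq:lin}), the segment from $Az$ to $2^{k+i}(F(x)-F(x'))$ has length at most $\omega(\delta)|z|$, and its distance from $0$ is at least $|z|/C_\KK$. Since $\nabla G_0$ decays rapidly,
\[
\big|G(F(x)-F(x'))-G(A(x-x'))\big|\le C_\KK\,\omega(\delta)\,2^{(k+i)d}(1+|z|)^{-d-1}.
\]
So replacing the kernel by $G(A(x-x'))$ costs at most $C_\KK\omega(\delta)\|v_l\|_2^2$. The new kernel defines the Fourier multiplier $|\det A|^{-1}\psi(2^{-k-i}A^{-T}\xi)^2$, which is bounded by $C_\KK$.

By (\ref{eq:comm}) we may now replace $v_l$ by $\Delta(\rho_lv)$, at a cost $o(1)$. The symbol of $\Delta$ is bounded by $1$ and vanishes for $|\xi|\le2^{k-1}$. Writing $\mathcal F$ for the unitary Fourier transform, we obtain
\begin{multline}\label{eq:symbol}
\|PZ_{f,l}^*v_l\|_2^2\le\int_{|\xi|\ge2^{k-1}}\frac{\psi(2^{-k-i}A^{-T}\xi)^2}{|\det A|}\,|\mathcal F(\rho_lv)(\xi)|^2\,d\xi\\
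+C_\KK\,\omega(\delta)\|v_l\|_2^2+o(1).
\end{multline}

\emph{Step 4: averaging the symbol.} We have $\psi(\zeta)^2\le2^d|\zeta|^{-d}$. Hence, for $|\xi|\ge2^{k-1}$,
\[
\frac{\psi(2^{-k-i}A^{-T}\xi)^2}{|\det A|}\le4^d\,2^{id}\,\frac{|\xi|^d}{|\det A|\,|A^{-T}\xi|^d}\le C_0\,2^{id}\,w_f(\xi_l).
\]
Here $\xi_l$ is the unit covector at $\Phi_\beta^{-1}x_l$ in the direction of $\xi$. The constant $C_0$ comes only from comparing the Riemannian and Euclidean metrics on $Y_\alpha$ and $Y_\beta$.

Since $\xi_l$ does not depend on $f$, we can integrate (\ref{eq:symbol}) in $f$ using $\int w_f(\xi_l)\,d\tau(f)\le c(\tau)$. As $\sum\|\rho_lv\|_2^2\le1$, this yields
\[
\int\sum_l\|PZ_{f,l}^*v_l\|_2^2\,d\tau(f)\le C_0\,2^{id}c(\tau)+C_\KK\,\omega(\delta)+o(1).
\]
Insert this into (\ref{eq:cs}). The numbers $b_\vartheta(\tau)$ and $c(\tau)$ are bounded in terms of $\KK$, so the lemma follows on choosing first $\delta$ small and then $k$ large.
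\end{proof}

\begin{prop}\label{p:LY}
Let $\tau$ be mean dispersive. There are $p>d$, $\sigma\in(d/p,1)$, $\theta_1<1$, $C>0$ and a neighborhood $\UU$ of $\tau$ such that
\[
\|M_\nu^n\varphi\|_{\sigma,p}\le C\theta_1^n\|\varphi\|_{\sigma,p}+C\|\varphi\|_\infty
\qquad(\nu\in\UU,\ \varphi\in B^{\sigma,p},\ n\ge0).
\]
\end{prop}

\begin{proof}
Assume first that $N=1$ in Definition~\ref{d:md}.

\emph{Step 1: constants.} Choose $R$ with $a(\tau)<\log R<-\log(b(\tau)c(\tau))$. As $s\to0^+$ we have, uniformly in $x$,
\[
\int(J_f(x)/R)^s\,d\tau(f)\le1+s(a(\tau)-\log R)+O(s^2).
\]
So we can fix $s>0$, $\theta\in(0,1)$, $\Lambda\ge1$ and a neighborhood $\UU_0$ of $\tau$ such that, for $\nu\in\UU_0$, $f\in\G_\nu$ and $x,y\in X$,
\begin{gather*}
R\,b(\nu)c(\nu)\le\theta,\qquad \int(J_g(x)/R)^s\,d\nu(g)\le\theta,\\
\|Df_x\|\le\Lambda,\qquad \sum_{f(x')=y}J_f(x')^{-1}\le\Lambda,\qquad J_f(x)\,b(\nu)c(\nu)\le\Lambda .
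\end{gather*}
Fix $p\ge4d$ with $\theta^{p-3}\Lambda\le1$. Let $n\ge1$ and $K\ge4$ be integers to be chosen, and put
\[
\sigma=d/p+1/K\le1/2.
\]
In Steps 2--4, constants $C$ are independent of $n$, $K$, $j$, $k$ and $\nu$.

\emph{Step 2: distant scales.} The change of variables formula and the chain rule give
\[
\|T_{\nu^n}u\|_p\le C\Lambda^n\|u\|_p,\qquad
\|\nabla T_{\nu^n}u\|_p\le C\Lambda^{2n}(\|u\|_p+\|\nabla u\|_p).
\]
By (\ref{eq:bern}), $\|\Delta_kT_{\nu^n}\Delta_ju\|_p\le C\Lambda^{2n}\min(1,2^{j-k})\|\Delta_ju\|_p$. Since $\min(\sigma,1-\sigma)\ge d/p$, we get, for all $j,k\ge0$,
\begin{equation}\label{eq:far}
2^{k\sigma}\|\Delta_kT_{\nu^n}\Delta_j\varphi_\alpha\|_p\le C\Lambda^{2n}\,2^{-|k-j|d/p}\,\|\varphi\|_{\sigma,p}.
\end{equation}

\emph{Step 3: neighboring scales.} Take a cutoff $\vartheta$ equal to $1$ on $(0,R^n]$ and to $0$ on $[2R^n,\infty)$, and write $T_{\nu^n}=T_{\nu^n}^\vartheta+T_{\nu^n}^{1-\vartheta}$. We have $\vartheta(J)^2\le2R^n/J$. Step 1 and Remark~\ref{r:abc} therefore give
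\[
b_\vartheta(\nu^n)c(\nu^n)\le2\theta^n,\qquad b_{1-\vartheta}(\nu^n)c(\nu^n)\le\Lambda^n.
\]
We claim that there are $k_0>K+1$ and a neighborhood $\UU\subset\UU_0$ of $\tau$, depending on $n$ and $K$, such that
\begin{align*}
\|\Delta_kT_{\nu^n}^\vartheta P_{k+i}\|_{L^2\to L^2}^2&\le(2C_0+1)\,2^{id}\theta^n,\\
\|\Delta_kT_{\nu^n}^{1-\vartheta}P_{k+i}\|_{L^2\to L^2}^2&\le(2C_0+1)\,2^{id}\Lambda^n
\end{align*}
for all $\nu\in\UU$, $k\ge k_0$, $|i|\le K+1$ and all pairs of charts. Otherwise one of these inequalities, with $i$ and the charts fixed, would fail along sequences $\nu_\ell\to\tau$ and $k_\ell\to\infty$. The measures $\nu_\ell^n$ are supported in a single compact set, so this contradicts Lemma~\ref{l:key} with $\eta=2^{id}\theta^n$.

In the supremum norm, $T_{\nu^n}^\vartheta$ has norm at most $1$. The norm of $T_{\nu^n}^{1-\vartheta}$ is at most
\[
\sup_x\nu^n\{f:J_f(x)\ge R^n\}\le\sup_x\int(J_f(x)/R^n)^s\,d\nu^n(f)\le\theta^n .
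\]
Apply the Riesz--Thorin theorem to the two parts separately. Since $\Lambda\theta^{p-2}\le\theta$,
\[
\|\Delta_kT_{\nu^n}P_{k+i}\|_{L^p\to L^p}\le C\,2^{id/p}\big(\theta^{n/p}+(\Lambda\theta^{p-2})^{n/p}\big)\le C\,2^{id/p}\theta^{n/p}.
\]
Take $i=j+1-k$ and use $P_{j+1}\Delta_j=\Delta_j$. For $k\ge k_0$ and $|j-k|\le K$ we obtain
\begin{equation}\label{eq:near}
2^{k\sigma}\|\Delta_kT_{\nu^n}\Delta_j\varphi_\alpha\|_p\le C\theta^{n/p}\,2^{(k-j)/K}\|\varphi\|_{\sigma,p}\le2C\theta^{n/p}\|\varphi\|_{\sigma,p}.
\end{equation}

\emph{Step 4: summation.} By (\ref{eq:local}), (\ref{eq:far}) and (\ref{eq:near}), for $k\ge k_0$,
\[
2^{k\sigma}\|\Delta_k(M_\nu^n\varphi)_\beta\|_p\le C\big(K\theta^{n/p}+\Lambda^{2n}2^{-Kd/p}\big)\|\varphi\|_{\sigma,p}.
\]
Fix an integer $\kappa\ge4$ with $\Lambda^22^{-\kappa d/p}<1$, and put $K=\kappa n$. Then fix $n$ so large that the coefficient on the right is at most $1/2$. For $k<k_0$ the left side is at most $C2^{k_0}\|\varphi\|_\infty$. Therefore
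\begin{equation}\label{eq:LY}
\|M_\nu^n\varphi\|_{\sigma,p}\le\tfrac12\|\varphi\|_{\sigma,p}+C'\|\varphi\|_\infty\qquad(\nu\in\UU).
\end{equation}

For general $N$, apply the above to $\tau^N$. By continuity of $\nu\mapsto\nu^N$, the inequality (\ref{eq:LY}) holds for $M_\nu^{nN}$ when $\nu$ is near $\tau$. The argument of Step 2 does not use mean dispersion, and it shows that $M_\nu$ itself is bounded on $B^{\sigma,p}$, uniformly near $\tau$. Since $M_\nu$ does not increase $\|\cdot\|_\infty$, the proposition follows by iteration.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:gap}]
Write $M=M_\tau$ and $B=B^{\sigma,p}$, with $\sigma,p$ from Proposition~\ref{p:LY}. We use only the inequality of that proposition, so the proof applies with the same space $B$ to every $\nu\in\UU$.

(1) and (2). The powers of $M$ are bounded on $B$. By Theorem~\ref{t:KL}(1), its spectrum on the unit circle consists of finitely many semisimple eigenvalues of finite multiplicity, and the rest lies in a smaller disk. Let $\pi$ be the spectral projection for the unit circle. It satisfies the estimate in (1).

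Choose $n_i\to\infty$ with $z^{n_i}\to1$ for each of these eigenvalues $z$. Then $M^{n_i}\to\pi$ on $B$, so $\|\pi\varphi\|_\infty\le\|\varphi\|_\infty$. By density, $\pi$ extends to $C(X)$ with the same range, and $M^n(\varphi-\pi\varphi)\to0$ uniformly for all $\varphi\in C(X)$. Hence every continuous unitary eigenvector lies in the range of $\pi$, and this range is $U_\tau$.

If $\|\varphi\|_{C^\gamma}\le1$ and $0<t\le1$, mollification gives $\varphi'$ with $\|\varphi-\varphi'\|_\infty\le Ct^\gamma$ and $\|\varphi'\|_{C^1}\le C/t$. So $\|M^n(\varphi-\pi\varphi)\|_\infty\le C(t^\gamma+\lambda^n/t)$. Take $t=\lambda^{n/2}$.

(3). Let $M\varphi=z\varphi$, with $|z|=\|\varphi\|_\infty=1$. If $|\varphi(x)|=1$, strict convexity of the disk gives $\varphi(f(x))=z\varphi(x)$ for every $f\in\G_\tau$. Hence $M^n(\varphi^k)(x)=z^{kn}\varphi(x)^k$ for all $k,n\ge1$. If $z^k$ were not an eigenvalue, the Ces\`aro means of $z^{-kn}M^n(\varphi^k)$ would tend to zero by (2), a contradiction. So all powers of $z$ are eigenvalues, which proves (3).

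(4). By (2), the Ces\`aro means of $M^n\varphi$ converge uniformly to $E\varphi$, where $E$ is a positive projection onto $H=\ker(M-I)$. If $\varphi\in H$ is real and $L$ is compact and invariant, then the set where $\varphi|_L$ is maximal is invariant. Thus $\varphi$ is constant on each minimal set, and it attains its extrema over $X$ on minimal sets. So an element of $H$ is determined by its values on the minimal sets.

Distinct minimal sets are disjoint. Given finitely many of them, choose a continuous $\varphi$ with prescribed constant values on them. Then $E\varphi$ takes the same values. It follows that $\sharp\Min(\tau)=\dim H$, and that $H$ has a basis $\{t_L\}$, where $t_L$ equals $1$ on $L$ and $0$ on the other minimal sets.

Define $\mu_L(\varphi)$ to be the value of $E\varphi$ on $L$. This is a stationary measure carried by $L$. Its support is invariant, hence equal to $L$. We have
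\begin{equation}\label{eq:E}
E\varphi=\sum_{L\in\Min(\tau)}\mu_L(\varphi)\,t_L .
\end{equation}
A stationary measure $\mu$ satisfies $\mu(\varphi)=\mu(E\varphi)$, so $\mu=\sum_L\mu(t_L)\mu_L$. This proves (4).

(5). Let $\varphi$ be the distance to the union of the minimal sets, and let $q=(\dim U_\tau)!$. Then $\pi\varphi\ge0$, and $\frac1q\sum_{j<q}M^j\pi\varphi=E\varphi=0$. So $\pi\varphi=0$. By (2), $\sum_nM^n\varphi(x)<\infty$, and thus $\varphi(x_n)\to0$ almost surely.

The minimal sets are invariant and at positive distance from one another, and the maps are uniformly Lipschitz. Hence the orbit tends to a single minimal set. So $t_L(x_n)$ converges to the indicator of the event $\dist(x_n,L)\to0$. Taking expectations gives $t_L=T_{L,\tau}$.

Finally, for continuous $\phi$, the variables $\phi(x_{n+1})-M\phi(x_n)$ are bounded martingale differences, so their averages tend to zero almost surely. Letting $\phi$ range over a countable dense set, we see that almost surely every limit of the empirical measures is stationary. Such a limit is carried by the minimal set $L$ to which the orbit tends, and so equals $\mu_L$.
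\end{proof}

\begin{rem}\label{r:count}
The argument for (4) applies equally to $M^q$. Thus, for mean dispersive $\tau$ and any $q\ge1$,
\[
\sharp\Min(\tau^q)=\dim\ker(M_\tau^q-I)\le\dim U_\tau,
\]
with equality for $q=(\dim U_\tau)!$.
\end{rem}

\begin{proof}[Proof of Theorem~\ref{t:analytic}]
Apply Proposition~\ref{p:LY} to $\tau(v_0)$. The operator $M_{\tau(v)}$ on $B^{\sigma,p}$ is affine in $v$. So its Riesz projection for a small disk around $1$ is real-analytic near $v_0$, with constant rank $\sharp\Min(\tau(v_0))$. Its range contains $\ker(M_{\tau(v)}-I)$. This kernel has the same dimension, because the minimal sets do not depend on $v$.

Hence the Riesz projection is the projection $E_v$ of (\ref{eq:E}). Now $T_{L,\tau(v)}=E_v\varphi_L$, where $\varphi_L$ is a fixed smooth function equal to $1$ on $L$ and to $0$ on the other minimal sets. Also $\mu_{L,\tau(v)}(\varphi)=E_v\varphi(x)$ for a fixed $x\in L$. Both expressions are real-analytic in $v$.
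\end{proof}

\subsection{Proofs of results in \ref{Stability}}

\begin{proof}[Proof of Theorem~\ref{t:noise}]
Write $\nu=\tau_\eps$. We first bound $b(\nu^n)$ and $c(\nu^n)$ independently of $n$. By (N1), $M_\nu^*\mu\le C_\eps\vol$ for every probability measure $\mu$. So $b(\nu^n)\le C_\eps$.

Put $\Psi_n=\int w_f\,d\nu^n(f)$. By (\ref{eq:one}), $\int\Psi_n\,d\widehat{\vol}=1$. The chain rule and (N1) give
\[
\Psi_{n+1}(\xi)=\int w_f(\xi)\,\Psi_n(\hat f\xi)\,d\nu(f)\le C_\eps\max_{f\in\G_\nu}\|w_f\|_\infty .
\]
So $c(\nu^n)$ is bounded too. Consequently $\nu$ is mean dispersive as soon as $a(\nu^n)\to-\infty$.

(1). Let $\ell=\int\log J_f\,d\nu(f)$, so that $a(\nu^n)=\max\sum_{j<n}M_\nu^j\ell$. Let $y_n$ be a maximizing point. Every limit of $\frac1n\sum_{j<n}(M_\nu^*)^j\delta_{y_n}$ is stationary. If $\mu(\ell)<0$ for all stationary $\mu$, it follows that $\limsup a(\nu^n)/n<0$, and $\nu$ is mean dispersive. Conversely, mean dispersion gives $a(\nu^N)<0$, and $N\mu(\ell)\le a(\nu^N)$ for every stationary $\mu$.

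(2). For a diffeomorphism $f$, the operator $W_fu=J_f^{1/2}\cdot(u\circ f)$ is unitary on $L^2(X)$, and $W_{g\circ f}=W_fW_g$. Let $\Pi_0$ be the average of $W_{g_t}$ over $|t|\le\eps$, and put
\[
\Pi=\int W_f\,d\nu(f)=\Big(\int W_f\,d\tau(f)\Big)\Pi_0 .
\]
By (N1), $\Pi_0$ has a bounded kernel. So it is compact, and $\Pi$ maps $L^2$ boundedly into $L^\infty$.

We claim that $\|\Pi_0\|<1$. Otherwise, by compactness, $\|\Pi_0u\|_2=1$ for some unit vector $u$. By strict convexity and continuity in $t$, the vector $W_{g_t}u$ is independent of $t$, hence equal to $u$. So the probability measure $\mu=|u|^2\vol$ is invariant under $g_t$ for all $|t|\le\eps$. By (N2), its support is open as well as closed, so it is all of $X$.

Now take $t=(\eps,0,\dots,0)$ and a small ball $D$ around the sink of $V_1$. Then $g_t(\overline D)\subset D$. The non-empty open set $D\setminus g_t(\overline D)$ has $\mu$-measure zero by invariance. This contradiction proves the claim.

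It follows that
\[
\max_x\int J_f(x)^{1/2}\,d\nu^n(f)=\|\Pi^n1\|_\infty\le C\|\Pi_0\|^{n-1}\to0 .
\]
By Jensen's inequality, $a(\nu^n)\to-\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:stab}]
Since $\OO$ is metrizable, it suffices to argue along an arbitrary sequence $\nu_i\to\tau$. Let $B$ be the space of Proposition~\ref{p:LY}. The functions $f\mapsto\varphi(f(x))$, with $x\in X$ and $\|\varphi\|_{\sigma,p}\le1$, are bounded and equicontinuous. Hence
\[
\sup_{\|\varphi\|_{\sigma,p}\le1}\|M_{\nu_i}\varphi-M_\tau\varphi\|_\infty\to0 .
\]
Apply Theorem~\ref{t:KL}(2), with $\lambda$ so close to $1$ that all eigenvalues of $M_\tau$ of modulus at least $\lambda$ are unitary. Choose the disks $D_z$ so that none contains a root of unity of order at most $\dim U_\tau$ other than its center. For large $i$, the space $U_{\nu_i}$ lies in the range of $\sum_zQ_{i,z}$, which has dimension $\dim U_\tau$. This proves the first assertion.

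Suppose that $\tau$ is stable. Then these two spaces coincide, and $\pi_{\nu_i}=\sum_zQ_{i,z}$ on $B$. By Theorem~\ref{t:gap}(3), the only eigenvalue of $M_{\nu_i}$ in $D_z$ is $z$ itself. The multiplicity of $1$ is the number of minimal sets. So (1) follows from Theorem~\ref{t:KL}(2).

The same theorem gives $\pi_{\nu_i}\varphi\to\pi_\tau\varphi$ and $E_i\varphi\to E\varphi$ uniformly for $\varphi\in B$, where $E_i$ and $E$ are the projections (\ref{eq:E}) for $\nu_i$ and $\tau$. All these operators have norm one on $C(X)$, so the convergence extends to every $\varphi\in C(X)$.

Let $s=\sharp\Min(\tau)$. Consider any subsequence along which the $s$ ergodic stationary measures of $\nu_i$ converge. Their limits are $\tau$-stationary. Each $\mu_{L,\tau}=\lim E_i^*\mu_{L,\tau}$ is a convex combination of these limits. Being extremal, it is one of them. So the $s$ limits are exactly the measures $\mu_{L,\tau}$. This yields bijections $L\mapsto L_i$ with $\mu_{L_i,\nu_i}\to\mu_{L,\tau}$.

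Finally, let $\varphi_L$ be continuous, equal to $1$ on $L$ and to $0$ on the other minimal sets of $\tau$. By (\ref{eq:E}), $\|E_i\varphi_L-T_{L_i,\nu_i}\|_\infty\to0$. Since $E_i\varphi_L\to E\varphi_L=T_{L,\tau}$, this proves (2).
\end{proof}

\begin{lem}\label{l:dom}
Let $\nu$ and $\nu'$ be mean dispersive. Suppose that for every $x\in X$ and $f\in\G_\nu$ there is $f'\in\G_{\nu'}$ with $f(x)=f'(x)$. Then $\dim U_\nu\ge\dim U_{\nu'}$.
\end{lem}

\begin{proof}
Let $q=(\dim U_{\nu'})!$. The minimal sets of $(\nu')^q$ are disjoint and invariant for $\nu^q$. So each contains a minimal set of $\nu^q$. Now apply Remark~\ref{r:count}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:dense}]
(1). Every $\tau_\eps$ is mean dispersive by Theorem~\ref{t:noise}(2). So $D$ is finite, and it is non-increasing by Lemma~\ref{l:dom}.

Suppose that $D(\eps')=D(\eps)$ for some $\eps'>\eps$. If $\nu$ is close to $\tau_\eps$, then by (N2) the pair $(\nu,\tau_{\eps'})$ satisfies the hypothesis of Lemma~\ref{l:dom}. Together with the first assertion of Theorem~\ref{t:stab}, this gives
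\[
D(\eps')\le\dim U_\nu\le D(\eps).
\]
So $\tau_\eps$ is stable. At every other $\eps$, the positive integer $D$ drops immediately to the right. This happens at most $D(\eps_1)-1$ times in $[\eps_1,\eps_0)$.

(2). By (1), and since $\tau_\eps\to\tau$ as $\eps\to0$, the stable systems are dense in $\Mc(\Diff^r(X))$. They also form an open set. The finitely supported measures are dense: partition a support into finitely many non-empty Borel sets of small diameter, move the mass of each set to one of its points, and perturb the weights to make them positive. This proves (2).
\end{proof}

\section{Examples}\label{Examples}

\begin{ex}[Cooperation without contraction]\label{e:anosov}
Let $A$ be a hyperbolic automorphism of $\TT^2$. All maps in a small $C^1$ neighborhood $\mathcal V$ of $A$ preserve a constant cone field, and expand its vectors by a factor at least $\Lambda>1$. For a system supported in $\mathcal V$, every sequence of compositions stretches any curve tangent to the cones to a definite size. So there is no point of equicontinuity, and nothing like mean stability holds. Still, an open and dense subset of these systems satisfies Theorem~\ref{t:main}.

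Here $B^{\sigma,p}$ cannot be replaced by a H\"older space. Let $\tau$ be finitely supported in $\mathcal V$, and fix $n$, $x$ and $0<\gamma<1$. Put $Y=\{f(x):f\in\G_{\tau^n}\}$ and $\varphi=\dist(\cdot,Y)^\gamma$. Then $\|\varphi\|_{C^\gamma}$ is bounded independently of $n$, and $M_\tau^n\varphi(x)=0$. For sufficiently small $v$ in the cone, $M_\tau^n\varphi(x+v)\ge(\Lambda^n|v|/2)^\gamma$. Hence $M_\tau$ has spectral radius at least $\Lambda^\gamma>1$ on every $C^\gamma(\TT^2)$.
\end{ex}

\begin{ex}[Finitely many samples of the noise]
Let $f$ be any diffeomorphism, for instance one with infinitely many sinks \cite{Ne}. Let $\eps$ lie outside the exceptional set of Theorem~\ref{t:dense}(1) for $\tau=\delta_f$. This set can accumulate only at $0$. Draw $t_1,t_2,\dots$ independently and uniformly from $\{|t|\le\eps\}$, and put $f_j=g_{t_j}\circ f$. Almost surely $\frac1s\sum_{j\le s}\delta_{f_j}\to\tau_\eps$ in the topology $\OO$.

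So, for all large $s$, the system generated by $f_1,\dots,f_s$ with equal probabilities is stable. It remains stable under all small $C^1$ perturbations of the maps and small changes of the probabilities, and Theorem~\ref{t:analytic} applies to it.
\end{ex}

\begin{ex}[A non-invertible system]
Let $f(x,y)=(2x,h(y))$ on $\TT^2$, where $h$ is a north--south diffeomorphism of the circle with $0<h'<1/2$ at its sink. Put $\tau=\delta_f$. For small $\eps$, a thin annulus around the attracting circle is invariant for $\tau_\eps$, and all maps in $\G_{\tau_\eps}$ have Jacobian less than one on it. Every point enters this annulus in bounded time with uniformly positive probability. So the annulus carries all stationary measures.

By Theorem~\ref{t:noise}(1), $\tau_\eps$ is mean dispersive. Hence Theorem~\ref{t:gap} holds for all nearby systems. These include finitely generated systems of maps of degree two with a positive Lyapunov exponent.
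\end{ex}

\end{document}
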